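\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sine}{\operatorname{Sine}}
\newcommand{\Sineb}{\operatorname{Sine}_\beta}
\newcommand{\Airyb}{\operatorname{Airy}_\beta}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\ind}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}

\title{On the determinantal structure of the $\Sineb$ and $\Airyb$ processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $\Sineb$ process is a mixture of determinantal processes with analytic kernels and non-atomic reference measures if and only if $\beta\le2$. The kernel is the sine kernel with its linear phase replaced by the random phase function of $\Sine_{\beta'}$, where $1/\beta=1/\beta'+1/2$. This expresses all correlation functions and gap probabilities through two stochastic differential equations. At the soft edge we pass the threshold $\beta=2$. For every $\beta>0$ we write the Laplace transforms of all correlation functions of $\Airyb$ as averaged determinants of a Feynman--Kac kernel. Its noise has variance $4/\beta-2$, so it vanishes at $\beta=2$ and is imaginary for $\beta>2$.
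\end{abstract}

\section{Introduction}

The local limits of beta-ensembles are the $\Sineb$ process in the bulk \cite{KS,VV,Nakano} and the $\Airyb$ process at the soft edge \cite{RRV}. For $\beta=2$ they are determinantal. Recall that a point process is \emph{determinantal} with kernel $K$ and reference measure $\nu$ if its $k$th factorial moment measure is
\[
\det[K(x_i,x_j)]_{i,j\le k}\,\nu(dx_1)\cdots\nu(dx_k),\qquad k\ge1.
\]
For general $\beta$ the limits are described by diffusions and random operators, in which no determinant is visible even at $\beta=2$.

Qu and Valk\'o \cite{QV} took up the question of how the two descriptions are related. They expressed the pair correlation function of $\Sineb$ through a diffusion and recovered the classical formulas for $\beta=2,4$. We show that the determinants themselves persist away from $\beta=2$, for correlations of all orders. The kernel becomes random, and the classical formulas are the case of zero noise.

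\subsection{Results in the bulk}

For $0<\beta<2$ set
\begin{equation}\label{eq:theta}
\theta=\frac{\beta}{2-\beta},\qquad \beta'=2\theta,\qquad\text{so that}\qquad \frac1\beta=\frac1{\beta'}+\frac12 .
\end{equation}
Let $Z$ and $\sqrt2\,W$ be independent two-sided complex Brownian motions with standard real and imaginary parts. The first one drives the Killip--Stoiciu diffusion with parameter $\beta'$,
\begin{equation}\label{eq:alpha}
d\alpha_\lambda=\lambda\tfrac{\beta'}4e^{\beta'u/4}\,du+\Re[(e^{-i\alpha_\lambda}-1)\,dZ],\qquad \alpha_\lambda(-\infty)=0,\quad\lambda\in\R .
\end{equation}
Put $\psi(\lambda)=\alpha_\lambda(0)$. This function is analytic and increasing, and the preimage of a uniformly shifted copy of $2\pi\Z$ is $\Sine_{\beta'}$; see \cite[Section 2]{QV}. Our kernel is
\begin{equation}\label{eq:K}
K(x,y)=\frac{\sin\frac12(\psi(x)-\psi(y))}{\pi(x-y)} .
\end{equation}
The second Brownian motion drives, for $\Im\lambda>0$ and $u\le0$,
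\begin{equation}\label{eq:S}
dS_\lambda=(i\lambda-v)S_\lambda\,du+\sqrt v\,(dW-S_\lambda^2\,d\overline W),\qquad v(u)=\frac{2-\beta}{\beta+2|u|}.
\end{equation}
Let $S(\lambda)$ be the value at time $0$ of the solution started from $0$ at time $-\infty$. We will show that $S$ and $e^{i\psi}$ define analytic maps from the upper half-plane to the unit disk. The Herglotz formula
\begin{equation}\label{eq:nu}
\Re\frac{1+e^{i\psi}S}{1-e^{i\psi}S}(x+iy)=cy+\frac1\pi\int_\R\frac{y\,\nu(dt)}{(x-t)^2+y^2}
\end{equation}
then defines a random measure $\nu$ (and a constant $c\ge0$).

\begin{theorem}[The sine kernel for $\Sineb$]\label{thm:bulk}
Let $0<\beta<2$. Almost surely $\nu$ has no atoms, $K$ is nonnegative definite, and there is a determinantal process with kernel $K$ and reference measure $\nu$. Averaging its law over $Z$ and $W$ gives $\Sineb$. In particular, the correlation functions of $\Sineb$ satisfy
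\[
\rho_\beta^{(k)}(x_1,\dots,x_k)\,dx_1\cdots dx_k=E\big[\det[K(x_i,x_j)]\,\nu(dx_1)\cdots\nu(dx_k)\big],
\]
and for every bounded Borel set $A$,
\[
P(\Sineb\text{ has no points in }A)=E\det(1-K)_{L^2(A,\nu)} .
\]
\end{theorem}

The case $\beta=2$ corresponds to $\psi(\lambda)=\lambda$, $S=0$ and $\nu(dx)=dx$, which is the usual sine kernel. For $\beta=1$ we have $\beta'=2$, so the GOE bulk limit is conditionally determinantal with a kernel built from the GUE phase function.

The range of $\beta$ is sharp. Some regularity is needed to state this, since any fixed configuration is determinantal with respect to its own counting measure. Call a determinantal process \emph{regular} if its reference measure is locally finite and non-atomic, and its kernel is Hermitian, nonnegative definite and real analytic on $\R^2$.

\begin{theorem}[Threshold at $\beta=2$]\label{thm:iff}
The $\Sineb$ process is a mixture of regular determinantal processes if and only if $\beta\le2$.
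\end{theorem}

\subsection{Results at the edge for general $\beta>0$}

At the edge we can treat $\beta>2$ as well, by allowing a complex kernel. Let $B$ be a two-sided standard Brownian motion. Up to a sign, the points $\Lambda_1<\Lambda_2<\cdots$ of $\Airyb$ are the Dirichlet eigenvalues of $-\partial_x^2+x+\frac2{\sqrt\beta}B'$ on $\R_+$. We use a different potential and noise level, on the whole line:
\[
U(x)=\begin{cases}x,&x\ge0,\\ \frac2\beta x,&x<0,\end{cases}\qquad\qquad \sigma=\sqrt{4/\beta-2}.
\]
Thus $\sigma$ is imaginary when $\beta>2$. Let $\mathsf p_t(x,y)=(4\pi t)^{-1/2}e^{-(x-y)^2/4t}$. Write $E_t^{x,y}$ for the average over the corresponding Brownian bridge $\omega$ from $x$ to $y$ in time $t$, independent of $B$, and let $L$ be the occupation density of $\omega$. Define
\begin{equation}\label{eq:G}
G_t(x,y)=\mathsf p_t(x,y)\,E_t^{x,y}\exp\Big(-\int_0^tU(\omega_s)\,ds-\sigma\int_\R L\,dB\Big).
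\end{equation}

\begin{theorem}[Determinantal formula for $\Airyb$]\label{thm:edge}
For every $\beta>0$, $k\ge1$ and $t_1,\dots,t_k>0$,
\begin{equation}\label{eq:edge}
E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}e^{-t_1\Lambda_{j_1}-\dots-t_k\Lambda_{j_k}}=E\int_{\R_+^k}\det[G_{t_i}(x_i,x_j)]_{i,j\le k}\,dx,
\end{equation}
and the right side converges absolutely. If $\beta\ge2$ and $g(\lambda)=\sum_iu_ie^{-t_i\lambda}$ is a finite sum with complex $u_i$, then
\begin{equation}\label{eq:fred}
E\prod_j(1+g(\Lambda_j))=E\det\Big(1+\sum_iu_iG_{t_i}\Big)_{L^2(\R_+)} .
\end{equation}
The determinant, defined by its Fredholm series, is bounded by a deterministic constant.
\end{theorem}

Formula \eqref{eq:edge} determines all correlation functions of $\Airyb$. At $\beta=2$ we get $G_t(x,y)=\mathsf p_t(x,y)e^{t^3/12-t(x+y)/2}$, and \eqref{eq:edge} becomes Okounkov's formula for the Laplace transforms of the Airy kernel determinants \cite{Ok}.

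\subsection{Strategy of the proof}

We continue the tridiagonal or CMV model with parameter $\beta'$ beyond row $n$, with a different growth rate for the parameters, and fill the first $n$ orthogonal polynomials with free fermions. After a truncation, the particles and the holes form a two-component log-gas. An exchange of one particle with one hole removes the holes from the loop equation, and what remains is the loop equation with parameter $\beta$.

In the bulk, the coefficients before row $n$ produce $K$, and those after it produce $S$. At the edge, the change of growth rate produces the kink in $U$. Both sides of \eqref{eq:edge} turn out to be entire in $1/\beta$, which carries the identity across $\beta=2$.

\subsection{Historical background}

For the determinantal and Pfaffian formulas at $\beta=1,2,4$, see \cite{For}. The matrix models for general $\beta$ are due to Dumitriu and Edelman \cite{DE} and to Killip and Nenciu \cite{KN}. The closest result to Theorem \ref{thm:edge} is the Feynman--Kac formula of Gorin and Shkolnikov \cite{GS}, which we use. Its paths are confined to a half-line, and its noise does not vanish at $\beta=2$.

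The gas in Section \ref{sec:finite} has the two-component weight of Forrester and Baker--Forrester \cite{For2,BF}. The parameter change $\theta\mapsto\theta/(1+\theta)$ has an algebraic counterpart in the stable limit of Macdonald superpolynomials \cite{BLM}. The particle--hole duality that we use is in \cite{Bor}. Our model was suggested by the theorem of Chhaibi and Najnudel \cite{CN} that multiplicative chaos on the circle has independent Verblunsky coefficients, since negative powers of the Vandermonde determinant are correlation functions of that chaos. The proofs do not use this connection.

\subsection{Recent results}

Assiotis and Najnudel \cite{AN} expressed all correlation functions of $\Sineb$ as moments of a stochastic zeta function. Decay estimates are proved in \cite{DM}, and analyticity of the pair correlation in $\beta$ in \cite{LQVV}. Assiotis \cite{A} found the leading large-distance term, whose form changes at $\beta=2$. At the edge, Xu \cite{Xu} gave a nonnegative Brownian expansion of the joint Laplace moments. These representations are not determinantal.

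Our bulk formula stops at $\beta=2$, and we leave the following question open.

\begin{problem}
Find an analogue of Theorem \ref{thm:edge} for $\Sineb$ with $\beta>2$, using a non-Hermitian kernel.
\end{problem}

\subsection{Outline of the paper}

Section \ref{sec:prelim} collects known facts, and Section \ref{sec:finite} treats the finite model. Theorems \ref{thm:bulk} and \ref{thm:iff} are proved in Section \ref{sec:bulk}, and Theorem \ref{thm:edge} in Section \ref{sec:edge}. The Appendix contains the operator theory needed at the edge.

\section{Preliminaries on beta-ensembles}\label{sec:prelim}

We handle the line and the circle together. On the line let $s(u)=u$ and $V(u)=u^2/2$. On the circle we identify $u$ with $e^{iu}$ and let $s(u)=2\sin(u/2)$ and $V=0$. In both cases put
\[
\kappa=s'/s,\qquad \Delta(y)=\prod_{i<j}|s(y_i-y_j)| .
\]

\subsection{Orthogonal polynomials}

Let $\mu$ be a probability measure with orthonormal polynomials $p_j$. Its \emph{orthogonal polynomial ensemble} of size $n$ is the law proportional to $\Delta(y)^2\prod_{i\le n}\mu(dy_i)$. It is determinantal with kernel $\sum_{j<n}p_j(z)\overline{p_j(w)}$, and
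\begin{equation}\label{eq:OPE}
E\prod_i(1-g(y_i))=\det\Big[\delta_{jk}-\int gp_j\overline{p_k}\,d\mu\Big]_{0\le j,k<n}.
\end{equation}

On the circle we need the following facts from \cite{Simon}. The Schur function $f$ of $\mu$ is defined by $\int\frac{\zeta+z}{\zeta-z}\mu(d\zeta)=\frac{1+zf}{1-zf}$. If $\gamma_0,\gamma_1,\dots$ are the Verblunsky coefficients, then the Schur iterates $f_0=f,f_1,\dots$ and the Blaschke products $\cB_j=p_j/p_j^*$ satisfy
\begin{equation}\label{eq:schur}
f_j=\frac{\gamma_j+zf_{j+1}}{1+\bar\gamma_jzf_{j+1}},\qquad \cB_{j+1}=\frac{z\cB_j-\bar\gamma_j}{1-\gamma_jz\cB_j},\qquad \cB_0=1 .
\end{equation}
Multiplying all coefficients by a unimodular constant multiplies $f$ by that constant. Two Schur functions with the same first $l$ coefficients differ by at most $2|z|^l$.

Khrushchev's formula states that $|p_j|^2\mu$ has Schur function $\cB_jf_j$. By the Christoffel--Darboux formula, the ensemble of size $n$ has kernel
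\begin{equation}\label{eq:CD}
\frac{1-\cB_n(z)\overline{\cB_n(w)}}{1-z\bar w}\qquad\text{with respect to }|p_n|^2\mu .
\end{equation}

\subsection{Matrix models and their limits}\label{subs:models}

Given positive numbers $c_j=O(j)$, define a random measure $\mu$ from independent coefficients as follows.
\begin{itemize}
\item On the line, $J$ is the semi-infinite Jacobi matrix with diagonal entries $a_j\sim N(0,1)$ and off-diagonal entries $b_j$, where $r_j=b_j^2\sim\mathrm{Gamma}(c_j)$, $j\ge1$. It is self-adjoint by Carleman's criterion, and $\mu$ is its spectral measure at the first basis vector.
\item On the circle, $\gamma_{j-1}$ has density $\frac{c_j}\pi(1-|\gamma|^2)^{c_j-1}$, and $r_j=1-|\gamma_{j-1}|^2$.
\end{itemize}
The monic orthogonal polynomial of degree $l$ has squared norm $r_1\cdots r_l$.

Let $\mu_M$ be the measure with $M$ atoms obtained by keeping the $M\times M$ corner of $J$, or by replacing $\gamma_{M-1}$ with an independent uniform point $\eta$ of the circle. Any given moment of $\mu_M$ equals that of $\mu$ once $M$ exceeds a deterministic bound.

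The measure $w=|p_{M-1}|^2\mu_M$ has the coefficients of $\mu_M$ in reverse order. Indeed, on the line it is the spectral measure at the last basis vector. On the circle, \eqref{eq:schur} and Khrushchev's formula give the coefficients $-\eta\bar\gamma_{M-2},\dots,-\eta\bar\gamma_0,\eta$.

\begin{proposition}[\cite{DE,KN}]\label{prop:DE}
If $c_j=\theta j$, then the atoms of $\mu_M$ have density proportional to $\Delta^{2\theta}e^{-\sum V}$. The masses of $w$ are independent of the atoms and have the $\mathrm{Dirichlet}(\theta,\dots,\theta)$ law.
\end{proposition}

\begin{proposition}[\cite{KS}]\label{prop:KS}
The angles of the circular beta-ensemble of size $n$, multiplied by $n$, converge in law to $\Sineb$. If $c_j=\theta j$ for $j\le n$, then the continuous functions $\psi_n$ given by
\[
e^{i\psi_n(\lambda)}=\cB_n(e^{i\lambda/n})/\cB_n(1),\qquad \psi_n(0)=0,
\]
converge to $\psi$ in finite-dimensional distributions.
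\end{proposition}

The indexing in \cite{KS} differs by one. This is harmless, since $\psi_n$ is increasing and $E\psi_n(\lambda)=\lambda$.

\begin{proposition}[\cite{RRV,GS}]\label{prop:GS}
Let $\lambda_1>\dots>\lambda_n$ have density proportional to $\Delta^\beta e^{-\beta\sum\lambda_i^2/4}$.
\begin{enumerate}
\item The sequence $n^{1/6}(2\sqrt n-\lambda_j)$, $j\ge1$, converges to $(\Lambda_j)$ in finite-dimensional distributions.
\item If $2m$ is the even one of $\lfloor n^{2/3}\rfloor$ and $\lfloor n^{2/3}\rfloor-1$, then $E\sum_i\lambda_i^{2m}\le C(4n)^m$.
\item For each $t>0$, almost surely,
\[
\sum_je^{-t\Lambda_j}=\int_0^\infty\mathsf p_t(x,x)\,E_t^{x,x}\Big[\ind(\omega\ge0)\,e^{-\int_0^t\omega_sds-\frac2{\sqrt\beta}\int L\,dB}\Big]dx .
\]
\end{enumerate}
\end{proposition}

\section{The finite model}\label{sec:finite}

Let $0<\beta<2$. From now on we take
\begin{equation}\label{eq:c}
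c_j=\theta j+(j-n)_+ .
\end{equation}
The goal of this section is the following identity.

\begin{proposition}\label{prop:finite}
Given $\mu$, let $y=(y_1,\dots,y_n)$ be its orthogonal polynomial ensemble. The unconditional law of $y$ has density proportional to
\begin{equation}\label{eq:target}
\Delta(y)^\beta\exp\Big(-\frac1{1+\theta}\sum_iV(y_i)\Big).
\end{equation}
\end{proposition}

We first work with $\mu_M$, where $M=n+m$ and $m=2d+1$.

\begin{lemma}\label{lem:gas}
Let $y$ be the orthogonal polynomial ensemble of size $n$ of $\mu_M$, and let $x_1,\dots,x_m$ be the remaining atoms in random order. Then $(x,y)$ has density proportional to
\begin{equation}\label{eq:gas}
\Delta(x)^2\cdot\Delta(x_1,\dots,x_m,y_1,\dots,y_n)^{2\theta}\,e^{-\sum V(x_a)-\sum V(y_i)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $z_i$ be the atoms, $\mu_i$ and $w_i$ their masses under $\mu_M$ and $w$, and $q(z)=\prod(z-z_i)$. The function $z_i\mapsto1/(\mu_i\overline{q'(z_i)})$ is orthogonal in $L^2(\mu_M)$ to all polynomials of degree at most $M-2$. It is therefore a multiple of $p_{M-1}$, and $w_i\mu_i|q'(z_i)|^2$ does not depend on $i$.

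For an index set $A$ of size $m$ we have $\prod_{i\in A}|q'(z_i)|=\Delta(z)\Delta(z_A)/\Delta(z_{A^c})$. Hence $\Delta(z_{A^c})^2\prod_{i\notin A}\mu_i$ is proportional, as a function of $A$, to $\Delta(z_A)^2\prod_{i\in A}w_i$. Given $\mu_M$, the set of remaining indices thus equals $A$ with probability
\[
\frac1D\,\Delta(z_A)^2\prod_{i\in A}w_i,\qquad D=\prod_{l=1}^{m-1}r_{M-1}\cdots r_{M-l}=\prod_{j=n+1}^{M-1}r_j^{\,j-n}.
\]
The value of $D$ is Heine's formula for the measure $w$.

The law of the coefficients under \eqref{eq:c} has density proportional to $D$ with respect to their law for $c_j=\theta j$. So $D$ cancels, and Proposition \ref{prop:DE} applies. The Dirichlet average of $\prod_{i\in A}w_i$ is a constant, which gives \eqref{eq:gas}.
\end{proof}

Let $\mathcal P_d$ be the space of polynomials in $y$ (trigonometric polynomials on the circle) of degree at most $d$ in each variable.

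\begin{lemma}\label{lem:exchange}
Under \eqref{eq:gas}, every $F\in\mathcal P_d$ satisfies
\[
E\Big[(1+\theta)\partial_1F+\Big(2\theta\sum_{j\ge2}\kappa(y_1-y_j)-V'(y_1)\Big)F\Big]=0 .
\]
\end{lemma}

\begin{proof}
The density is absolutely continuous in $y_1$, and the singularities $|u|^{2\theta-1}$ of its derivative are integrable. After integrating by parts in $y_1$, it remains to show that
\begin{equation}\label{eq:exch}
2E\Big[F\sum_a\kappa(y_1-x_a)\Big]=E\,\partial_1F .
\end{equation}
Let $\ell_a(u)=\prod_{b\ne a}s(u-x_b)/s(x_a-x_b)$. Lagrange interpolation gives $\sum_a\ell_a(u)Q(x_a)=Q(u)$ whenever $Q$ has degree at most $d$. Divide the case $Q=1$ by $\prod_bs(u-x_b)$ and differentiate. This yields
\[
\sum_a\kappa(u-x_a)=\sum_a\ell_a(u)\kappa(u-x_a).
\]

The product $\Delta(x)^2\ell_a(y_1)$ is symmetric under the exchange $x_a\leftrightarrow y_1$, because the factors involving these variables are $\prod_{b\ne a}s(y_1-x_b)s(x_a-x_b)$. The rest of \eqref{eq:gas} is symmetric in all $M$ variables, and $\kappa$ is odd. Displaying only the first argument of $F$, we find that the left side of \eqref{eq:exch} equals
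\[
E\sum_a\ell_a(y_1)\big(F(y_1)-F(x_a)\big)\kappa(y_1-x_a).
\]
The function $Q(u)=(F(y_1)-F(u))\kappa(y_1-u)$ is a (trigonometric) polynomial of degree at most $d$. So the sum equals $Q(y_1)=\partial_1F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:finite}]
The operator
\[
\cL=(1+\theta)\sum_i\partial_i^2+2\theta\sum_{i<j}\kappa(y_i-y_j)(\partial_i-\partial_j)-\sum_iV'(y_i)\partial_i
\]
preserves the finite-dimensional space of symmetric elements of $\mathcal P_d$. Let $E_\beta$ be the expectation under \eqref{eq:target}. Since $2\theta/(1+\theta)=\beta$, we have
\[
E_\beta[\bar Q\,\cL F]=-(1+\theta)E_\beta[\nabla\bar Q\cdot\nabla F].
\]
So $\cL$ is symmetric on this space, and its kernel consists of the constants. Every symmetric $F\in\mathcal P_d$ can therefore be written as $E_\beta F+\cL Q$ with $Q\in\mathcal P_d$ symmetric.

Lemma \ref{lem:exchange}, applied to $\partial_iQ$ in the variable $y_i$ and summed over $i$, gives $E\,\cL Q=0$. Thus $EF=E_\beta F$ in the truncated model.

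The conditional mean of $F$ given the measure depends on finitely many moments, so it is the same for $\mu$ and $\mu_M$ when $d$ is large. The same holds for $|F|^2$. Hence the two symmetric laws in the proposition have the same moments, and \eqref{eq:target} is determined by its moments.
\end{proof}

\section{The bulk limit}\label{sec:bulk}

We use the circular model with \eqref{eq:c}. For $z=e^{i\lambda/n}$ put
\[
I_n(\lambda)=\cB_n(z)/\cB_n(1),\qquad S_n(\lambda)=z\,\cB_n(1)f_n(z).
\]
The function $\cB_n$ depends on $\gamma_0,\dots,\gamma_{n-1}$. The function $f_n$ depends on the later coefficients, and its law is rotation invariant. So $S_n$ is independent of $I_n$ and has the law of $zf_n(z)$. Fix $0<p<\min(\theta,1)$.

\begin{lemma}\label{lem:future}
The function $S$ is well defined and has an analytic version with $|S|\le1$. We have $S_n\to S$ in law, locally uniformly in the upper half-plane. For $0<y<1$,
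\begin{equation}\label{eq:Ybound}
E\big(1-|S(x+iy)|^2\big)^{-p}\le Cy^{-p(1+p)/(1+\theta)} .
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:past}
Along a subsequence there is a coupling in which, almost surely,
\begin{itemize}
\item $\psi_n\to\psi$ uniformly on a complex neighborhood of each compact interval;
\item $S_n\to S$ and $I_n\to I$ locally uniformly in the upper half-plane, where $I$ is an analytic extension of $e^{i\psi}$ with $|I|<1$.
\end{itemize}
\end{lemma}

We first derive the theorem from the two lemmas.

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
Lift $|p_n|^2\mu$ periodically to $\R$ by $z=e^{ix/n}$, multiply it by $2\pi n$, and call the result $\nu_n$. Given $\mu$, the points $ny_i\in(-\pi n,\pi n]$ are determinantal with respect to $\nu_n$. By \eqref{eq:CD}, after conjugating by a unimodular function, their kernel is
\[
K_n(x,y)=\frac{\sin\frac12(\psi_n(x)-\psi_n(y))}{2\pi n\sin\frac{x-y}{2n}} .
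\]
Khrushchev's formula and the periodization of the Poisson kernel give
\[
\Re\frac{1+I_nS_n}{1-I_nS_n}(x+iy)=\frac1\pi\int\frac{y\,\nu_n(dt)}{(x-t)^2+y^2}.
\]

In the coupling of Lemma \ref{lem:past}, $K_n\to K$ locally uniformly, so $K$ is nonnegative definite. The harmonic functions converge, so $\nu_n\to\nu$ vaguely. Thus the conditional factorial moment measures converge. By Hadamard's inequality, their masses on $[-R,R]^k$ are at most $C_R^k$, with $C_R$ random but independent of $n$ and $k$.

It follows that the conditional laws converge almost surely to a determinantal law with kernel $K$ and reference measure $\nu$. By bounded convergence their averages converge to its average. Propositions \ref{prop:finite} and \ref{prop:KS} identify this limit as $\Sineb$.

It remains to exclude atoms. Let $h$ be the left side of \eqref{eq:nu}. Given $I$ and $|S(\lambda)|$, the argument of $S(\lambda)$ is uniform, so $h(\lambda)$ has conditional mean $1$. Also $h\le4(1-|S|^2)^{-1}$. Since $p<\theta$, the bound \eqref{eq:Ybound} gives
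\[
y^p\,E\int_{-R}^Rh(x+iy)^{1+p}\,dx\le CR\,y^{p(\theta-p)/(1+\theta)}\to0\qquad\text{as }y\to0 .
\]
An atom of mass $a$ at $x_0\in(-R,R)$ would give $h(x+iy)\ge a/(2\pi y)$ for $|x-x_0|\le y$. Then $y^p\int_{-R}^Rh^{1+p}dx\ge2(a/2\pi)^{1+p}$ for all small $y$. By Fatou's lemma this has probability zero.
\end{proof}

\subsection{Convergence of the two analytic functions}

\begin{proof}[Proof of Lemma \ref{lem:future}]
Fix $\lambda$ with $y=\Im\lambda>0$, and note that $v(u)=1/(\theta+(1+\theta)|u|)$. Let $S^T$ solve \eqref{eq:S} with $S^T(-T)=0$. By It\^o's formula, $Y=(1-|S^T|^2)^{-1}$ satisfies
\begin{equation}\label{eq:Y}
dY=\big[v(2Y-1)-2yY(Y-1)\big]du+dN,\qquad d\langle N\rangle=2vY(Y-1)\,du,
\end{equation}
with a local martingale $N$. The drift is at most $2vY$, so $S^T$ stays in the open unit disk.

For $T'>T$, the difference $\delta=S^{T'}-S^T$ solves a linear equation, which gives
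\[
|\delta(0)|=|\delta(-T)|\exp\Big(-yT-\int_{-T}^0v\,du-\Re\int_{-T}^0\sqrt v\,(S^T+S^{T'})\,d\overline W\Big).
\]
The last term has quadratic variation at most $2\int v$. Hence $E|\delta(0)|\le e^{-yT}$, and $S(\lambda)=\lim_TS^T(0)$ exists in $L^1$.

Let $y<1$ and $T>1/y$. For $u\le-1/y$ we have $v\le y$, so the drift in \eqref{eq:Y} is at most $y(3-Y)$. Therefore $EY(-1/y)\le3$. The drift of $Y^p$ is always at most $p(1+p)vY^p$, so
\[
EY(0)^p\le3^p\exp\Big(p(1+p)\int_{-1/y}^0v\,du\Big).
\]
Letting $T\to\infty$ proves \eqref{eq:Ybound}.

For the convergence, replace $f_{n+\lfloor Tn\rfloor}$ by $0$. This changes $f_n(e^{i\lambda/n})$ by at most $2e^{-y\lfloor Tn\rfloor/n}$. Run the first recursion in \eqref{eq:schur} downward in $j$, with time $u=(n-j)/n$. For $\zeta=e^{i\lambda/n}f_{j+1}$ we have
\[
f_j=\zeta+\gamma_j-\bar\gamma_j\zeta^2+O(|\gamma_j|^2),\qquad E[f_j\mid\zeta]=(1-E|\gamma_j|^2)\zeta .
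\]
Moreover $E\gamma_j^2=0$, $nE|\gamma_j|^2=n/(1+c_{j+1})\to v(u)$ uniformly, and $E|\gamma_j|^4=O(n^{-2})$.

The diffusion approximation theorem \cite[Section 11.2]{SV} now gives convergence to $S^T$, jointly for finitely many $\lambda$. Letting $T\to\infty$, the finite-dimensional distributions of $S_n$ converge to those of $S$. Montel's theorem gives tightness, and with it the analytic version of $S$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:past}]
Fix $z$ on the circle, and let $X_j$ be the angular derivative of $\arg\cB_j$ at $z$. By \eqref{eq:schur},
\[
X_0=0,\qquad X_j=(1+X_{j-1})\xi_j,\qquad \xi_j=\frac{1-|\gamma_{j-1}|^2}{|1-\gamma_{j-1}z\cB_{j-1}(z)|^2}.
\]
By rotation invariance, $\xi_j$ is independent of $X_{j-1}$ and has the law of $\Re\frac{1+\gamma_{j-1}}{1-\gamma_{j-1}}$. For $j\le n$ its density is proportional to $t^{\theta j-1}(1+t)^{-2\theta j-1}$. It is thus a ratio of independent Gamma variables with shapes $\theta j$ and $\theta j+1$.

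Multiplying Mellin transforms shows by induction that $X_j$ is such a ratio with shapes $\theta j$ and $\theta+1$. Since $\psi_n'=X_n/n$, for every real $x$ we get
\[
E\,\psi_n'(x)^{1+p}=\frac{\Gamma(\theta n+1+p)\,\Gamma(\theta-p)}{n^{1+p}\,\Gamma(\theta n)\,\Gamma(\theta+1)}\le C .
\]
So the integrals $\int_{-R}^R(\psi_n')^{1+p}$, $R=1,2,\dots$, are tight. Pass to a subsequence and a Skorokhod coupling in which these integrals, the values of $\psi_n$ at the rationals, and $S_n$ all converge almost surely.

Almost surely $\cB_n(0)\ne0$, and then
\[
\psi_n'(\lambda)=\sum_\zeta\frac{2\Im\zeta}{(\lambda-\zeta)(\lambda-\bar\zeta)},
\]
where $\zeta$ runs over the zeros of $I_n$. A zero with $|\Re\zeta|\le R+1$ and $\Im\zeta\le1$ contributes at least $2(\Im\zeta)^{-p}$ to $\int_{-R-2}^{R+2}(\psi_n')^{1+p}$. Hence there is a random $\varepsilon>0$, independent of $n$, such that all zeros are at distance at least $\varepsilon$ from $[-R,R]$.

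Comparing the sums term by term, $|\psi_n'(\lambda)|\le4\psi_n'(x)$ whenever $x\in[-R,R]$ and $|\lambda-x|\le\varepsilon/2$. Averaging over $x$ bounds $\psi_n'$ uniformly on the $\varepsilon/4$-neighborhood of $[-R,R]$. Vitali's theorem now gives the convergence of $\psi_n$, and then that of the bounded functions $I_n$. The limit $I$ is not constant, so $|I|<1$.
\end{proof}

\subsection{The obstruction for $\beta>2$}

\begin{proof}[Proof of Theorem \ref{thm:iff}]
The case $\beta<2$ is Theorem \ref{thm:bulk}, and $\beta=2$ is classical. Let $\beta>2$. We first show that the expected value of
\begin{equation}\label{eq:energy}
\sum_{x\ne y\in\Sineb\cap[-R,R]}|x-y|^{-3}
\end{equation}
is finite.

Let $\mathcal Z_n$ be the partition function of the circular beta-ensemble, and let $\chi$ be the characteristic polynomial in size $n-2$. The Dyson and Morris integrals \cite[Chapter 4]{For} give $\mathcal Z_{n-2}/\mathcal Z_n\le Cn^{-\beta}$ and $E|\chi(1)|^{2\beta}\le Cn^{2\beta}$. By Cauchy--Schwarz, the two-point function in size $n$ at the angles $0,\varphi$ is
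\[
n(n-1)\frac{\mathcal Z_{n-2}}{\mathcal Z_n}\,|1-e^{i\varphi}|^\beta\,E|\chi(1)\chi(e^{i\varphi})|^\beta\le Cn^2|n\varphi|^\beta .
\]
Since $\beta-3>-1$, Fatou's lemma proves the claim.

Suppose that $\Sineb$ is a mixture of regular determinantal processes. Then almost every component $(K,\nu)$ has infinitely many points and gives \eqref{eq:energy} a finite mean for all $R$. The function $\rho(x,y)=K(x,x)K(y,y)-|K(x,y)|^2$ is analytic, nonnegative and zero on the diagonal. Thus $\rho=(x-y)^2r(x,y)$ with $r$ analytic and nonnegative.

Assume that $r(x,x)\equiv0$. On a compact interval where $K(x,x)>0$, the function $(\rho(x,y)/K(x,x)K(y,y))^{1/2}$ is a pseudometric, being the sine of the angle between two lines in a Hilbert space. It is uniformly $o(|x-y|)$, so it vanishes. By analyticity $\rho\equiv0$, and the process has at most one point. This is impossible.

So the zeros of $r(x,x)$ are isolated. Since $\nu\ne0$ has no atoms, there is a bounded interval $A$ with $\nu(A)>0$ and $r\ge c>0$ on $A^2$. For large $R$ the mean of \eqref{eq:energy} is then at least $c\iint_{A^2}|x-y|^{-1}\nu(dx)\nu(dy)$.

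Cutting $A$ into pieces of length $\varepsilon$ and using Cauchy--Schwarz shows that $\{0<|x-y|\le\varepsilon\}\cap A^2$ has $\nu\otimes\nu$-measure at least $c'\varepsilon$. The double integral therefore diverges, a contradiction.
\end{proof}

\section{The edge limit}\label{sec:edge}

For $0<\beta<2$ consider
\[
H=-\partial_x^2+U(x)+\sigma B'(x)\qquad\text{on }L^2(\R).
\]
It is defined in the Appendix and shown there to be self-adjoint. Let $\mathsf P$ be the projection onto $L^2(\R_+)$. The main step is the following limit of Proposition \ref{prop:finite}.

\begin{proposition}\label{prop:edge}
Let $0<\beta<2$, and let $0\le g\le1$ be continuous with compact support. Then $\mathsf Pg(H)\mathsf P$ is almost surely trace class, and
\[
E\prod_j(1-g(\Lambda_j))=E\det(1-\mathsf Pg(H)\mathsf P).
\]
\end{proposition}

We will use that, for all $c,t>0$,
\begin{equation}\label{eq:L}
\sup_{x,y}E_t^{x,y}e^{c\|L\|_2^2}<\infty .
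\end{equation}
To see this, write $\|L\|_2^2=\frac1{2\pi}\int|\int_0^te^{i\xi\omega_s}ds|^2d\xi$. In the resulting formula for the moments, a drift multiplies a positive integrand by a unimodular factor. So the moments are largest for $x=y$. In that case $\|L\|_2^2$ is distributed as a multiple of the Brownian excursion area \cite{CSY}, which has Gaussian tails.

\begin{proof}[Proof of Theorem \ref{thm:edge}]
\emph{Step 1: both sides are entire in $\tau=2/\beta$.} Averaging over $B$ turns the right side of \eqref{eq:edge} into
\[
\sum_\pi\operatorname{sgn}\pi\int_{\R_+^k}\prod_i\mathsf p_{t_i}(x_i,x_{\pi(i)})\,E\exp\Big(\sum_i\int_0^{t_i}(\tau\omega_i^--\omega_i^+)+(\tau-1)\Big\|\sum_iL_i\Big\|_2^2\Big)dx .
\]
Here the $\omega_i$ are independent bridges from $x_i$ to $x_{\pi(i)}$, and $\omega^\pm$ denote positive and negative parts.

Each $\omega_i$ is a nonnegative linear function plus a centered bridge $\omega_i^0$. For $\tau$ in a compact subset of $\mathbb C$, the real part of the exponent is therefore at most
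\[
\sum_i\Big(-\tfrac12t_i(x_i+x_{\pi(i)})+C\max|\omega_i^0|+C\|L_i\|_2^2\Big).
\]
By \eqref{eq:L}, the expression is entire in $\tau$. The same bound gives the absolute convergence in \eqref{eq:edge}, and so justifies the averaging.

By inclusion--exclusion, the sum on the left of \eqref{eq:edge} is a fixed polynomial in sums $\sum_je^{-t\Lambda_j}$. Insert part 3 of Proposition \ref{prop:GS} and average over $B$. This gives integrals of the same type, over nonnegative bridges, with exponent $-\sum\int\omega_i+\tau\|\sum L_i\|_2^2$. So the left side is entire too. It suffices to prove \eqref{eq:edge} for $\beta<2$.

\emph{Step 2: the case $\beta<2$.} Apply Proposition \ref{prop:edge} to $\varepsilon g$ for $0\le\varepsilon\le1$. Each side has the form $E(1-\varepsilon)^N$, where $N$ is a sum of conditionally independent Bernoulli variables. The two variables $N$ have the same law, hence the same factorial moments:
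\begin{equation}\label{eq:ek}
E\,e_k\big(g(\Lambda_1),g(\Lambda_2),\dots\big)=E\,e_k\big(\mathsf Pg(H)\mathsf P\big).
\end{equation}
Here $e_k$ is the elementary symmetric function, applied on the right to the eigenvalues. By homogeneity we can drop the condition $g\le1$.

The Markov property of the bridge gives $\int_\R G_{t/2}(z,x)G_{t/2}(z,y)\,dz=G_t(x,y)$ almost surely for each $x,y$. By Step 1, $\int_0^\infty G_t(x,x)\,dx<\infty$ almost surely. Lemma \ref{lem:FK} and the closedness of $e^{-tH/2}$ then show that $e^{-tH/2}\mathsf P$ is Hilbert--Schmidt. Consequently $A_t=(e^{-tH/2}\mathsf P)^*e^{-tH/2}\mathsf P$ has kernel $G_t$ on $\R_+$ and trace $\int_0^\infty G_t(x,x)\,dx$.

Let $g$ increase to $\sum_iu_ie^{-t_i\lambda}$, where $u_i\ge0$. Then $\mathsf Pg(H)\mathsf P$ increases to $\sum_iu_iA_{t_i}$, and it converges in trace norm. By monotone convergence, \eqref{eq:ek} becomes
\[
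E\,e_k\Big(\sum_iu_ie^{-t_i\Lambda_j},\ j\ge1\Big)=\frac1{k!}\,E\int_{\R_+^k}\det\Big[\sum_iu_iG_{t_i}(x_a,x_b)\Big]_{a,b\le k}dx .
\]
Comparing the coefficients of $u_1\cdots u_k$ gives \eqref{eq:edge}.

\emph{Step 3: the Fredholm determinant.} If $\beta\ge2$, the noise factor in \eqref{eq:G} has modulus one. So $|G_t(x,y)|\le Ce^{-t(x+y)/2}$ on $\R_+^2$, with $C$ deterministic. By Hadamard's inequality, the $k$th term of the Fredholm series is at most $C^kk^{k/2}/k!$. We can therefore sum \eqref{eq:edge} over $k$. Doing this with $|u_i|$ shows that the left side of \eqref{eq:fred} converges absolutely. Doing it with $u_i$ proves \eqref{eq:fred}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:edge}]
Take the Jacobi matrix $J$ with \eqref{eq:c}, and set
\[
h=n^{-1/3},\qquad H_n=h^{-2}\big(2-J/\sqrt{\theta n}\big).
\]
Identify the $j$th basis vector with the normalized indicator of the cell $[(n-j)h,(n-j+1)h)$. Let $\Pi_n$ be the projection of $L^2(\R)$ onto these step functions. The cells in $\R_+$ are those with $j\le n$.

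The law \eqref{eq:target} is that of $\sqrt\theta\,\lambda$, with $\lambda$ as in Proposition \ref{prop:GS}. Put $D_n=g^{1/2}(H_n)\Pi_n$ and $D=g^{1/2}(H)$. By \eqref{eq:OPE}, Proposition \ref{prop:finite} and part 1 of Proposition \ref{prop:GS},
\[
E\det(1-\mathsf PD_n^2\mathsf P)\to E\prod_j(1-g(\Lambda_j)).
\]
The determinants lie in $[0,1]$. It is thus enough to find a coupling in which $\mathsf PD_n\to\mathsf PD$ in Hilbert--Schmidt norm, in probability.

\emph{Step 1: strong convergence.} Let $\nabla u(x)=(u(x)-u(x-h))/h$. Away from the first cell, the form of $H_n$ is
\begin{equation}\label{eq:En}
\cE_n(u,\varphi)=\int\tilde b_n\,\nabla u\,\nabla\bar\varphi+\int U_nu\bar\varphi,
\end{equation}
where on the $j$th cell
\[
\tilde b_n=\frac{b_j}{\sqrt{\theta n}},\qquad U_n=h^{-2}\Big(2-\frac{a_j+b_j+b_{j-1}}{\sqrt{\theta n}}\Big).
\]
At $x=(n-j)h$ we have $c_j/(\theta n)=1-h^2U(x)$, because $(1+\theta)/\theta=2/\beta$. For bounded $x$ we also have $Eb_j=\sqrt{c_j}+O(n^{-1/2})$ and $\operatorname{Var}b_j\to\frac14$, with bounded fourth central moments. Hence $a_j+2b_j$ has limiting variance $2$, and $2/\theta=\sigma^2$.

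The functional central limit theorem gives, locally uniformly in law,
\begin{equation}\label{eq:Uconv}
\tilde b_n\to1,\qquad \cU_n(x):=\int_0^xU_n\ \to\ \cU(x):=\int_0^xU+\sigma B(x).
\end{equation}
Choose a coupling in which this holds almost surely. By Lemma \ref{lem:res}, $D_n\to D$ strongly. The operators are self-adjoint, so $QD_n\to QD$ in Hilbert--Schmidt norm for every finite rank projection $Q$.

\emph{Step 2: bounded intervals.} Let $Q_l$ project onto the functions supported in $[0,T]$ that are constant on each of $l$ equal subintervals. The operator $D_n$ is $(H_n-i)^{-1}\Pi_n$ times a uniformly bounded operator. So Lemma \ref{lem:res} gives
\[
|D_nf(x)-D_nf(y)|^2\le C_T(|x-y|+h)\|f\|^2,\qquad x,y\in[0,T].
\]
This bounds the distance between the rows at $x$ and $y$ of the kernel of $D_n$. Integrating, we get $\|(\ind_{[0,T]}-Q_l)D_n\|_\HS^2\le C_TT(T/l+h)$.

\emph{Step 3: the tail.} The cells meeting $[T,\infty)$ have $j\le n'=n-\lfloor T/h\rfloor$. Choose $m$ as in part 2 of Proposition \ref{prop:GS} for the size $n'$. Since $g$ has compact support, for large $n$ we have $g(h^{-2}(2-\xi))\le C(\xi/2)^{2m}$ for all real $\xi$, with $C$ independent of $T$. Therefore
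\[
E\|\ind_{[T,\infty)}D_n\|_\HS^2\le C(4\theta n)^{-m}\sum_{j\le n'}E(J^{2m})_{jj}.
\]
Expanding over closed paths, $E(J^{2m})_{jj}$ is a polynomial in the $c_i$ with nonnegative coefficients. Replacing $n$ by $n'$ in \eqref{eq:c} can only increase the $c_i$. After this replacement, Proposition \ref{prop:finite} identifies the sum as $E\sum_iy_i^{2m}$ in size $n'$, which is at most $C(4\theta n')^m$. So
\[
\limsup_nE\|\ind_{[T,\infty)}D_n\|_\HS^2\le C\lim_n(n'/n)^m=Ce^{-T/2}.
\]

By Fatou's lemma, the bounds of Steps 2 and 3 also hold for $D$. Letting $n$, then $l$, then $T$ tend to infinity completes the proof.
\end{proof}

\section{Appendix}

Throughout, $0<\beta<2$.

\subsection{The operator $H$}

With $\cU$ as in \eqref{eq:Uconv}, put
\[
\cE(u,\varphi)=\int u'\bar\varphi'-\int\cU\,(u\bar\varphi)'.
\]
For $u\in L^2\cap H^1_{\mathrm{loc}}$ and $f\in L^2$, we write $Hu=f$ if $\cE(u,\varphi)=\int f\bar\varphi$ for all compactly supported $\varphi\in H^1$. This is the maximal Sturm--Liouville operator with potential $\cU'$. It is the adjoint of a densely defined symmetric operator \cite{EGNT}.

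\begin{lemma}\label{lem:sa}
Almost surely $H$ is self-adjoint.
\end{lemma}

\begin{proof}
We must show that $Hu=\pm iu$ forces $u=0$. Let $\tilde B$ interpolate $B$ linearly between the integers. There is a random $C$ such that $|\tilde B'|$ and $|B-\tilde B|$ are at most $C\sqrt R$ on $[-R,R]$ for all $R\ge1$. For $\varphi$ supported in $[-R,R]$ it follows that
\[
\cE(\varphi,\varphi)\ge\tfrac12\|\varphi'\|^2-CR\|\varphi\|^2 .
\]
Let $\chi=(1-|x|/R)_+$. The real part of $\cE(u,\chi^2u)=\pm i\|\chi u\|^2$ gives $\cE(\chi u,\chi u)=\|\chi'u\|^2$. Hence $\|(\chi u)'\|\le C\sqrt R\,\|u\|$. The imaginary part gives
\[
\|\chi u\|^2\le2\|\chi'u\|\,\|(\chi u)'\|\le CR^{-1/2}\|u\|^2 .
\]
Now let $R\to\infty$.
\end{proof}

\subsection{Approximation and the Feynman--Kac formula}

\begin{lemma}\label{lem:res}
Assume that \eqref{eq:Uconv} holds locally uniformly and that $H$ is self-adjoint. For nonreal $z$, $R>0$ and large $n$,
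\[
\|\nabla(H_n-z)^{-1}\Pi_nf\|_{L^2[-R,R]}\le C\|f\| .
\]
Moreover $g(H_n)\Pi_n\to g(H)$ strongly for every bounded continuous $g$. The same convergence holds for the Dirichlet restrictions $H^R$ of $H$ to $(-R,R)$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Let $u_n=(H_n-z)^{-1}\Pi_nf$, so that $\|u_n\|\le\|f\|/|\Im z|$. Let $\chi$ be a discretized Lipschitz cutoff equal to $1$ on $[-R-1,R+1]$. From \eqref{eq:En},
\[
\cE_n(\chi u_n,\chi u_n)=\Re\,\cE_n(u_n,\chi^2u_n)+\Re\int\tilde b_n(\nabla\chi)^2\,u_n(x)\overline{u_n(x-h)}\,dx\le C\|f\|^2 .
\]
Summation by parts bounds $|\int U_n|\chi u_n|^2|$ by $2\sup|\cU_n|\,\|\chi u_n\|\,\|\nabla(\chi u_n)\|$, where the supremum is over a fixed interval. This proves the gradient bound.

Every subsequence therefore has a further subsequence along which $u_n\to u$ locally uniformly and weakly in $L^2$, and $\nabla u_n\to u'$ weakly in $L^2_{\mathrm{loc}}$. Test the equation for $u_n$ against a discretized smooth function and sum by parts. In the limit we get $(H-z)u=f$.

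So the resolvents converge weakly. The identity $\Im z\,\|u_n\|^2=\Im\int u_n\bar f$ upgrades this to strong convergence. Extend $H_n$ by zero on the kernel of $\Pi_n$, and note that $\Pi_n\to1$ strongly. The statement about $g$ is then \cite[Theorem VIII.20]{RS}. The proof for $H^R$ is the same, with derivatives in place of differences.
\end{proof}

\begin{lemma}\label{lem:FK}
Fix $t>0$. Almost surely, every compactly supported $f\in L^2$ lies in the domain of $e^{-tH}$, and $e^{-tH}f=\int G_t(\cdot,y)f(y)\,dy$.
\end{lemma}

\begin{proof}
By Gaudreau Lamarre's Feynman--Kac formula for white noise on a bounded interval \cite{GL}, the kernel of $e^{-tH^R}$ is \eqref{eq:G} with the extra factor $\ind(\max|\omega|<R)$. These kernels increase to $G_t$ as $R\to\infty$ through the integers. By \eqref{eq:L}, $G_t$ and $G_{2t}$ are almost surely locally square integrable.

Let $m_R$ and $m$ be the spectral measures of $f$ for $H^R$ and $H$. Lemma \ref{lem:res} gives $m_R\to m$ weakly. Also
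\[
\sup_R\int e^{-2t\lambda}\,m_R(d\lambda)\le\iint|f(x)|\,G_{2t}(x,y)\,|f(y)|\,dx\,dy<\infty .
\]
So $f$ is in the domain of $e^{-tH}$, and $e^{-t\lambda}$ is uniformly integrable. It follows that
\[
\int e^{-t\lambda}\,m(d\lambda)=\iint\overline{f(x)}\,G_t(x,y)f(y)\,dx\,dy .
\]
Polarization finishes the proof.
\end{proof}

\end{document}
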